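\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem*{thmnn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}

\title{Fast Fourier transforms for solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $G$ be a finite group. A {\em Fourier transform} for $G$ is an isomorphism of algebras
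\[
\Phi:\bC[G]\longrightarrow\bigoplus_i\Mat_{d_i}(\bC),
\]
regarded as a square matrix of size $|G|$. A {\em linear circuit} is a sequence of gates, each of which forms $\alpha x+\beta y$, where $\alpha,\beta\in\bC$ are constants and $x,y$ are inputs or results of earlier gates. We write $L(G)$ for the least number of gates in a circuit that computes a Fourier transform for $G$. As is customary, the bases of the irreducible representations may be chosen freely, and the cost of finding the circuit is not counted. Logarithms are to the base $2$, and implied constants are absolute unless we say otherwise.

\medbreak

The classical fast Fourier transform gives $L(G)=O(|G|\log|G|)$ for abelian groups. Attempts to extend it have left the following three questions (see \cite{CB,MRsurvey,HU,umans} for their history).

\begin{enumerate}[(1)]
\item Is $L(G)=O(|G|\log|G|)$ for all solvable groups? \smallbreak
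\item Does the same bound hold for the groups $SL_2(\bF_q)$? \smallbreak
\item Is $L(G)\leq|G|(\log|G|)^{O(1)}$, or at least $L(G)\leq|G|^{1+o(1)}$, for all finite groups?
\end{enumerate}

\medbreak

We answer the first two questions affirmatively and make progress on the third. Let $\omega$ denote the exponent of matrix multiplication over $\bC$.

\begin{thmnn}
\begin{enumerate}[(a)]
\item For every finite solvable group $G$ we have
\[
L(G)=O(|G|\log|G|).
\]
The bound is achieved by a circuit whose constants have absolute value at most $2$.
\item There is an absolute constant $c$ with the following property. Let $n\geq2$, and suppose that each composition factor of $G$ is cyclic, or is of the form $PSL_2(\bF_q)$, or embeds in the symmetric group $S_n$. Then
\[
L(G)\leq n^c\,|G|\log|G|.
\]
\item For every $\varepsilon>0$ and every finite group $G$ we have
\[
L(G)=O_\varepsilon\bigl(|G|^{1+\frac37(\omega-2)+\varepsilon}\bigr).
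\]
\end{enumerate}
\end{thmnn}

Part (a) is optimal for circuits with bounded constants: by a theorem of Baum and Clausen \cite{BC}, such a circuit needs $\Omega(|G|\log|G|)$ gates for every group $G$. Part (b) with $n=2$ answers question (2). It also shows that every permutation group of degree $n$ has a Fourier transform with $n^{O(1)}|G|$ gates, and that the stronger bound in question (3) holds whenever all composition factors are cyclic, alternating, sporadic or of the form $PSL_2(\bF_q)$. We do not settle question (3) in general. For its weaker form, the remaining obstacle consists of the other groups of Lie type of bounded rank over large fields.

\medbreak

Our main tool is the reduction process used by Boyarchenko \cite{boyarchenko}, following a suggestion of Drinfeld, to construct base change maps for algebra groups. One restricts an irreducible representation to a normal subgroup, passes to the stabilizer of an isotypic component, and repeats until a Heisenberg representation appears. The latter is then handled by means of a maximal isotropic subgroup. We run this process on the whole group algebra, that is, on all irreducible representations at once. For a solvable group it cannot stop at a Heisenberg representation, so we split that representation off as a tensor factor and continue with a twisted group algebra. The splitting requires multiplication by dense matrices. Each of them, however, only passes from one maximal isotropic subgroup to another, and therefore reduces to abelian Fourier transforms.

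\medbreak

To our knowledge, the best earlier results are as follows. Baum \cite{baum} proved the bound $O(|G|\log|G|)$ for supersolvable groups, using the fact that their irreducible representations are monomial. For solvable groups, Beth's method \cite{beth,CB} gives $O(|G|^{3/2})$, or $O(|G|^{\omega/2+\varepsilon})$ with fast matrix multiplication. For $SL_2(\bF_q)$, Lafferty and Rockmore \cite{LR} obtained $O(q^4\log q)$, and Hsu and Umans \cite{HU} obtained the exponent $\omega/2$. Umans \cite{umans} then reached the exponent $\omega/2=1+\frac12(\omega-2)$ for all finite groups. Part (c), whose proof uses his theorem, lowers this exponent unless $\omega=2$. Parts (a) and (b) would not follow from these results even if $\omega=2$.

\medbreak

Part (a) is proved in Sections \ref{s:twisted}--\ref{s:reduction} by elementary means. The remaining sections use the classification of finite simple groups.

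\subsection*{Other sources} The algebra decomposition in Section \ref{s:reduction} is the theory of Clifford \cite{clifford} and Mackey \cite{mackey}. Clifford theory has been applied to Fourier transforms before, notably in \cite{rockmore,umans}. The expression of intertwiners of Heisenberg representations through partial Fourier transforms goes back to Weil \cite{weil}. Section \ref{s:chains} adapts the method of Clausen \cite{clausen} and of Maslen and Rockmore \cite{MR}, who treated symmetric and classical groups. Section \ref{s:general} is related to the double subgroup reduction of \cite{HU}.

\section{Twisted group algebras}\label{s:twisted}

\subsection{Linear circuits} The {\em cost} $L(M)$ of a matrix $M$ is the least number of gates needed to compute $v\mapsto Mv$. Cost is subadditive under products and direct sums, and is unchanged by complex conjugation. Permutation matrices cost nothing. A monomial matrix of size $n$ costs at most $n$, and an arbitrary one at most $n^2$. We will use the abelian case of the theorem in the following form.

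\begin{thm}[\cite{BCT}; see also \cite{CB}]\label{t:abelian}
The character table of an abelian group of order $n$ can be computed by a circuit with $O(n\log n)$ gates whose constants have absolute value at most $2$.
\end{thm}

Let $\bT\subset\bC^\times$ be the unit circle.

\begin{lem}\label{l:monomial}
Let $D$ be an abelian group of unitary monomial matrices of size $d$. There is a unitary matrix $F$ whose columns are common eigenvectors of $D$, and which is the product of a unitary monomial matrix and a direct sum of normalized character tables of abelian groups. In particular, $L(F)=O(d\log 2d)$.
\end{lem}

\begin{proof}
We may assume that $D$ permutes the coordinate lines transitively. Let $\delta$ be a basis vector and $D_0$ the stabilizer of $\bC\delta$. Extend the character by which $D_0$ acts on $\delta$ to a character $\chi:D\to\bT$. The vector $\chi(a)^{-1}a\delta$ depends only on the class of $a$ in $D/D_0$, and these vectors form the standard basis up to order and factors in $\bT$. In this basis $D$ acts by the product of $\chi$ and the regular representation of $D/D_0$. The latter is diagonalized by the character table of $D/D_0$.
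\end{proof}

\subsection{Notation and terminology} A {\em twisted group algebra} of $G$ is a $C^*$-algebra $A$ with a given basis of unitary elements $u_g$, $g\in G$, such that $u_1=1$ and $u_gu_h\in\bT u_{gh}$. From now on, a Fourier transform of $A$ means a $*$-isomorphism
\[
\Phi=\bigoplus\theta:A\longrightarrow\bigoplus_\theta\Mat_{d_\theta}(\bC).
\]
We also view $\Phi$ as the set of its components $\theta$. Put
\[
\lambda(G)=\max_A\ \min_\Phi\ L(\Phi)/|G|,
\]
where $A$ runs over the twisted group algebras of $G$. Then $L(G)\leq\lambda(G)|G|$, and $\lambda$ vanishes for the trivial group.

\medbreak

A $*$-isomorphism of twisted group algebras is {\em graded} if it takes each basis element to a multiple of a basis element. Let $\sigma$ be a graded automorphism of $A$, and let $\theta\in\Phi$. We denote by $\sigma\theta$ the member of $\Phi$ equivalent to $\theta\circ\sigma^{-1}$. There is a unitary matrix $W(\sigma,\theta)$, which we call the {\em intertwiner}, such that
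\[
(\sigma\theta)(\sigma(a))=W(\sigma,\theta)\,\theta(a)\,W(\sigma,\theta)^{-1}\qquad\text{for all }a\in A.
\]
By Schur's lemma it is unique up to $\bT$, and
\begin{equation}\label{e:cocycle}
W(\sigma\sigma',\theta)\in\bT\,W(\sigma,\sigma'\theta)W(\sigma',\theta),\qquad W(\Ad u_g,\theta)\in\bT\,\theta(u_g).
\end{equation}

\subsection{} The next invariant measures the price of removing a normal subgroup.

\begin{defin}\label{d:kappa}
For a finite group $N$, let $\kappa(N)$ be the least positive integer $\kappa$ such that every twisted group algebra $B$ of $N$ has a Fourier transform $\Phi$ and a group $\Sigma$ of graded automorphisms with the following properties:
\begin{enumerate}[(i)]
\item every graded automorphism of $B$ equals $\Ad u_n\circ\sigma$ for some $n\in N$ and $\sigma\in\Sigma$;
\item $L(\Phi)\leq\kappa|N|$;
\item for all $\sigma\in\Sigma$ and $\theta\in\Phi$, and a suitable choice of $W(\sigma,\theta)$, the map $M\mapsto W(\sigma,\theta)M$ on $\Mat_{d_\theta}(\bC)$ costs at most $\kappa d_\theta^2$.
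\end{enumerate}
\end{defin}

Up to scalars in $\bT$, the bound in (iii) also holds for $M\mapsto W^{-1}M$ and for $M\mapsto MW$, where $W=W(\sigma,\theta)$. Indeed, $W^{-1}$ is an intertwiner for $\sigma^{-1}$, and the transpose of $W$ is the complex conjugate of $W^{-1}$.

\section{Heisenberg representations}\label{s:heisenberg}

\subsection{} The irreducible representations of a twisted group algebra of an abelian group are Heisenberg representations, in the sense that all commutators of the $u_n$ act by scalars. The goal of this section is

\begin{prop}\label{p:heisenberg}
If $N\neq1$ is an elementary abelian $p$-group, then $\kappa(N)=O(\log|N|)$, uniformly in $p$.
\end{prop}

\subsection{The transform} Let $B$ be a twisted group algebra of $N$. The commutator
\[
\langle m,n\rangle=u_mu_nu_m^{-1}u_n^{-1}
\]
is an alternating bilinear form on the $\bF_p$-vector space $N$, with values in the $p$-th roots of unity. Write $N=R\oplus X\oplus Y$, where $R$ is the radical and $X,Y$ are isotropic subspaces in perfect duality. Over an isotropic subspace the extension $\bigcup_n\bT u_n$ of $N$ by $\bT$ is abelian, so it splits because $\bT$ is divisible. Choose splittings $r\mapsto z_r$, $x\mapsto a_x$ and $y\mapsto b_y$ over $R$, $X$ and $Y$. Passing to the basis $z_ra_xb_y$ of $B$ costs at most $|N|$.

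\medbreak

For a character $\chi$ of $R$, define a representation $\theta_\chi$ of $B$ on the space with orthonormal basis $\delta_v$, $v\in X$, by
\[
\theta_\chi(z_ra_xb_y)\,\delta_v=\chi(r)\langle y,v\rangle\,\delta_{v+x}.
\]
The $b_y$ act on the lines $\bC\delta_v$ by distinct characters, and the $a_x$ permute these lines transitively. Hence $\theta_\chi$ is irreducible. The $\theta_\chi$ are pairwise inequivalent and $|R||X|^2=|N|$, so they form a Fourier transform $\Phi$. For $f=\sum f(r,x,y)z_ra_xb_y$, the $(v+x,v)$ entry of $\theta_\chi(f)$ is
\[
\sum_{r\in R,\ y\in Y}f(r,x,y)\,\chi(r)\langle y,v\rangle.
\]
For each fixed $x$ this is the Fourier transform of the abelian group $R\oplus Y$. Thus $L(\Phi)=O(|N|\log|N|)$.

\subsection{The intertwiners} Let $\Sigma$ be the group of all graded automorphisms of $B$. The group $P=\bigcup_n\bT\,\theta_\chi(u_n)$ consists of monomial matrices and does not depend on $\chi$. Therefore every intertwiner $W=W(\sigma,\theta_\chi)$ normalizes $P$, and
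\[
D=\{W\theta_\chi(b_y)W^{-1}\mid y\in Y\}
\]
is an abelian group of unitary monomial matrices. The columns of $W$ are common eigenvectors of $D$, with pairwise distinct characters. So they agree, up to order and factors in $\bT$, with the columns of the matrix $F$ of Lemma \ref{l:monomial}. In other words, $W$ is the product of $F$ and a unitary monomial matrix. Applying $W$ to $d=|X|$ columns thus costs $O(d^2\log 2d)$. This proves Proposition \ref{p:heisenberg}.

\section{Reduction process for Fourier transforms}\label{s:reduction}

\subsection{} We now estimate the cost of one step of the reduction.

\begin{thm}[Reduction step]\label{t:reduction}
If $N$ is a normal subgroup of a finite group $G$, then
\[
\lambda(G)\leq3\kappa(N)+2+\max_{N\subseteq T\subseteq G}\lambda(T/N),
\]
where $T$ runs over the subgroups of $G$ containing $N$.
\end{thm}

Let $A$ be a twisted group algebra of $G$, and let $B$ be the span of the $u_n$, $n\in N$. Choose $\Phi$ and $\Sigma$ for $B$ as in Definition \ref{d:kappa}. Each $\Ad u_g$ restricts to a graded automorphism of $B$, and we write $g\theta$ and $W(g,\theta)$ for the corresponding objects. The elements $g$ with $\Ad u_g|_B\in\Sigma$ form a subgroup $G_0$, and $G=NG_0$ by property (i). Fix a set $Y\subseteq G_0$ of representatives for $G/N$, with $1\in Y$.

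\subsection{Decomposition of the algebra} Choose one member $\theta$ in each $G$-orbit on $\Phi$. Let $d$ be its dimension, $T\supseteq N$ its stabilizer, and $e\in B$ the corresponding central idempotent. Let $t_1,\dots,t_m\in Y$ represent the cosets in $G/T$.

\medbreak

The elements $u_{t_i}eu_{t_j}^{-1}$ are matrix units. The sum of the diagonal ones is central in $A$, and these sums, taken over all orbits, add up to $1$. Hence we have a $*$-isomorphism
\[
A\longrightarrow\bigoplus_{\text{orbits}}\Mat_m(eAe),\qquad a\longmapsto\bigl(e\,u_{t_i}^{-1}a\,u_{t_j}e\bigr)_{i,j}.
\]
Since $eu_ge=0$ for $g\notin T$, we have $eAe=\bigoplus_{x\in Y\cap T}Be\,u_x$. Identify $Be$ with $\Mat_d(\bC)$ by means of $\theta$, and put
\[
v_x=W(x,\theta)^{-1}u_x\in eAe\qquad(x\in Y\cap T),
\]
with $v_1=e$. These elements are unitary in $eAe$ and commute with $Be$. As $Be$ is a full matrix algebra, they form a basis of its centralizer $C$ in $eAe$, and $eAe=\Mat_d(\bC)\otimes C$. If $xx'\in Nx''$, then $v_xv_{x'}$ lies in $C\cap Be\,u_{x''}=\bC v_{x''}$. So $C$ is a twisted group algebra of $T/N$, and we obtain a $*$-isomorphism
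\begin{equation}\label{e:clifford}
A\longrightarrow\bigoplus_{\text{orbits}}\Mat_m(\bC)\otimes\Mat_d(\bC)\otimes C.
\end{equation}
Comparing dimensions gives
\begin{equation}\label{e:count}
\sum_{\text{orbits}}m^2d^2\,|T/N|=|G|.
\end{equation}

\subsection{Proof of Theorem \ref{t:reduction}} We show that \eqref{e:clifford} costs at most $(3\kappa+2)|G|$, where $\kappa=\kappa(N)$.

First write the input as $a=\sum_{y\in Y}b_yu_y$ with $b_y\in B$. This is a monomial change of coordinates, of cost at most $|G|$. Next compute $\Phi(b_y)$ for all $y$, at a total cost of at most $\kappa|G|$.

\medbreak

Now fix an orbit, indices $i,j$, and $x\in Y\cap T$. Only one term $b_yu_y$ contributes to the coefficient of $v_x$ in $eu_{t_i}^{-1}au_{t_j}e$, namely the one for which $g=t_i^{-1}yt_j$ lies in $Nx$. By the definition of intertwiners and by \eqref{e:cocycle},
\[
\theta(u_{t_i}^{-1}b_yu_{t_i})=W(t_i,\theta)^{-1}\,(t_i\theta)(b_y)\,W(t_i,\theta),
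\qquad eu_g\in\bT\,W(g,\theta)v_x,
\]
and $W(t_i,\theta)W(g,\theta)\in\bT\,W(yt_j,\theta)$. The coefficient of $v_x$ is therefore
\[
\zeta\cdot W(t_i,\theta)^{-1}\cdot(t_i\theta)(b_y)\cdot W(yt_j,\theta),
\]
where $\zeta\in\bT$ does not depend on $a$. The matrix $(t_i\theta)(b_y)$ has already been computed, and both $t_i$ and $yt_j$ lie in $G_0$. So this coefficient costs at most $(2\kappa+1)d^2$. By \eqref{e:count}, all the coefficients together cost at most $(2\kappa+1)|G|$. This gives the asserted bound for \eqref{e:clifford}.

\medbreak

For each orbit we now hold $m^2d^2$ elements of $C$. Applying one and the same cheapest Fourier transform of $C$ to each of them completes a Fourier transform of $A$. By \eqref{e:count}, this last stage costs at most $|G|\max_T\lambda(T/N)$, and Theorem \ref{t:reduction} follows.

\subsection{Proof of part (a)} By Proposition \ref{p:heisenberg}, there is an absolute constant $c_1$ such that $3\kappa(N)+2\leq c_1\log|N|$ for all elementary abelian groups $N\neq1$. We prove that $\lambda(G)\leq c_1\log|G|$ for solvable $G$, by induction on $|G|$. If $G\neq1$, a minimal normal subgroup $N$ is elementary abelian, and all subgroups of $G/N$ are solvable. Theorem \ref{t:reduction} gives
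\[
\lambda(G)\leq c_1\log|N|+c_1\log|G/N|=c_1\log|G|.
\]

The resulting circuit is assembled from unitary monomial matrices, character tables of abelian groups, and the normalizing factors in Lemma \ref{l:monomial}, which are at most $1$. If we use the circuits of Theorem \ref{t:abelian} throughout, the same estimates hold and all constants have absolute value at most $2$. This proves part (a).

\section{Reduction to quasisimple groups}\label{s:simple}

\subsection{} To treat arbitrary groups we must also remove nonabelian minimal normal subgroups.

\begin{lem}\label{l:power}
If $S$ is a nonabelian simple group, then $\kappa(S^k)\leq k\kappa(S)+1$.
\end{lem}

\begin{proof}
Let $B$ be a twisted group algebra of $S^k$. The commutators of basis elements from two different factors define a bicharacter of $S\times S$, which is trivial because $S$ is perfect. So, after a monomial change of coordinates, $B=B_1\otimes\dots\otimes B_k$, where the $B_i$ are twisted group algebras of $S$. We may arrange that any two factors related by a graded isomorphism are equal.

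Choose $\Phi_i$ and $\Sigma_i$ for $B_i$, making the same choice for equal factors. Put $\Phi=\bigotimes\Phi_i$, and let $\Sigma$ be generated by $\prod\Sigma_i$ and the permutations of equal factors. Property (i) holds because automorphisms of $S^k$ permute the simple factors. Applying the $\Phi_i$ one at a time gives (ii). An intertwiner for $\Sigma$ is a tensor product of intertwiners $W_i$ for the $\Sigma_i$, followed by a permutation matrix. If $W_i$ has size $d_i$ and $d=\prod d_i$, then multiplying a matrix of size $d$ by $1\otimes W_i\otimes1$ amounts to multiplying $(d/d_i)^2$ matrices of size $d_i$ by $W_i$. This gives (iii).
\end{proof}

Recall that a {\em section} of $G$ is a quotient of a subgroup of $G$.

\begin{cor}\label{c:sections}
Let $\mu\geq1$, and suppose that $\kappa(S)\leq\mu\log|S|$ for every nonabelian simple section $S$ of $G$. Then $\lambda(G)=O(\mu\log|G|)$.
\end{cor}

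\begin{proof}
By Proposition \ref{p:heisenberg} and Lemma \ref{l:power}, a minimal normal subgroup $N$ satisfies $3\kappa(N)+2\leq c_2\mu\log|N|$, with $c_2$ absolute. The hypothesis passes to sections of $G$, so the induction used for part (a) applies.
\end{proof}

\subsection{Covering groups} For a simple group, twisted algebras can be replaced by one ordinary group algebra. Given a finite group $\Ga$, let $\kappa_0(\Ga)$ be the least positive integer $\kappa$ for which there exist a Fourier transform $\Phi$ of $\bC[\Ga]$ and a subgroup $\Sigma\subseteq\Aut(\Ga)$ such that $\Aut(\Ga)=\Inn(\Ga)\Sigma$ and properties (ii), (iii) of Definition \ref{d:kappa} hold.

\begin{lem}\label{l:cover}
Let $\Ga$ be the universal covering group of a nonabelian simple group $S$, and let $Z$ be its center. Then $\kappa(S)\leq|Z|\kappa_0(\Ga)+1$.
\end{lem}

\begin{proof}
Let $B$ be a twisted group algebra of $S$. There is a unique homomorphism $\iota$ from $\Ga$ to the central extension $\bigcup_s\bT u_s$ that induces the identity of $S$. It identifies $B$ with the quotient of $\bC[\Ga]$ on which $Z$ acts by the character $\iota|_Z$. The members of $\Phi$ with this central character form a Fourier transform of $B$. To compute it, rescale the input, place it on representatives of $\Ga/Z$, and apply $\Phi$.

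A graded automorphism $\sigma$ of $B$ induces an automorphism of $S$, which lifts to an automorphism $\tilde\sigma$ of $\Ga$. The uniqueness of $\iota$ gives $\sigma\iota=\iota\tilde\sigma$. Hence the stabilizer of $\iota|_Z$ in $\Sigma$ acts on $B$ as a group with properties (i) and (iii).
\end{proof}

\subsection{Groups of Lie type}\label{ss:lie} We recall some facts about simple groups; see \cite{GLS}, Chapters 2, 5 and 6. Finitely many groups $S$ may always be ignored, since they affect only the implied constants. With finitely many exceptions, $\Ga$ is either the double cover of an alternating group $A_n$, $n\geq8$, or the group of fixed points of a Steinberg endomorphism of a simple simply connected algebraic group.

In the second case let $\ell$ be the rank of the algebraic group and $\nu$ its number of positive roots. Let $q$ be the order of the field of definition, or its square root for the Suzuki and Ree groups. Then $|Z|\leq\ell+1$, and $|\Ga|=q^{2\nu+\ell}$ up to a factor $2^{\pm O(\ell)}$.

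Call a set $J$ of simple roots {\em symmetric} if it is stable under all automorphisms of the Coxeter graph. A symmetric set determines a standard parabolic subgroup $P_J\subseteq\Ga$. Its index is $q^{\nu-\nu_J}$ up to a factor $2^{\pm O(\ell)}$, where $\nu_J$ is the number of positive roots spanned by $J$. The set $J$ also determines the subgroup $\Ga_J$ generated by the (possibly twisted) root subgroups attached to $\pm J$. Every automorphism of $\Ga$ is a product of inner, diagonal, field and graph automorphisms, and those of the last three kinds preserve $P_J$ and $\Ga_J$.

\section{Fourier transforms for $SL_2(\bF_q)$}\label{s:sl2}

\subsection{} Throughout this section, $\Ga=SL_2(\bF_q)$.

\begin{prop}\label{p:sl2}
We have $\kappa_0(\Ga)=O(\log q)$.
\end{prop}

Fix a nontrivial additive character $\psi$ of $\bF_q$, and put
\[
u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
h(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad
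w(t)=\begin{pmatrix}0&t\\-t^{-1}&0\end{pmatrix}.
\]
For a representation $\pi$ and $a\in\bF_q$, let $\pi_a$ be the subspace on which each $u(s)$ acts by $\psi(as)$. The group $\Ga$ has $O(q)$ irreducible representations, and each of them satisfies $\dim\pi_0\leq2$.

We use the Weil representations of $\Ga$ (\cite{bump}, \S4.1). Let $E$ be $\bF_q\times\bF_q$ or $\bF_{q^2}$, with its conjugation $x\mapsto\bar x$ and trace $\Tr$. Then $\Ga$ acts unitarily on the space with basis $\delta_x$, $x\in E$, in such a way that
\[
u(s)\delta_x=\psi(sx\bar x)\delta_x,\qquad
w(t)\delta_y=\pm q^{-1}\sum_{x\in E}\psi\bigl(t\Tr(x\bar y)\bigr)\delta_x,
\]
where the sign depends only on $E$. This action commutes with multiplication by the group $E^1=\{z\mid z\bar z=1\}$. Every irreducible representation of $\Ga$ occurs for at least one of the two algebras $E$.

\subsection{Choice of bases} For $a\neq0$ choose $x_a\in E$ with $x_a\bar x_a=a$. For a character $\chi$ of $E^1$, put
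\[
\xi_{\chi,a}=|E^1|^{-1/2}\sum_{z\in E^1}\chi(z)\,\delta_{zx_a}.
\]
For fixed $\chi$ these vectors lie in one eigenspace $V_\chi$ of $E^1$, and $\xi_{\chi,a}$ spans $(V_\chi)_a$. Embed each irreducible representation $\pi$ in some $V_\chi$. As a basis of $\pi$, take those $\xi_{\chi,a}$ that lie in $\pi$, together with an orthonormal basis of $\pi_0$. If $a,b\neq0$ and $\pi_a,\pi_b\neq0$, the corresponding matrix entry of $w(t)$ is
\begin{equation}\label{e:bessel}
\pi(w(t))_{ab}=\pm q^{-1}\sum_{z\in E^1}\chi(z)\,\psi\bigl(t\Tr(\bar z x_a\bar x_b)\bigr).
\end{equation}

Let $\Sigma$ be the group of automorphisms preserving the Sylow subgroup $\{u(s)\}$. By Sylow's theorem, $\Aut(\Ga)=\Inn(\Ga)\Sigma$. An intertwiner for $\Sigma$ takes eigenspaces of this subgroup to eigenspaces, so it has at most two nonzero entries in each row. This gives property (iii).

\subsection{Proof of Proposition \ref{p:sl2}} It remains to compute all the matrices $\pi(f)$, for $f\in\bC[\Ga]$, with $O(q^3\log q)$ gates. By Theorem \ref{t:abelian}, this many gates suffice to compute all the sums
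\begin{align*}
F_1(a,t)&=\sum_sf\bigl(u(s)h(t)\bigr)\psi(as),\\
F_2(a,t,b)&=\sum_{s,s'}f\bigl(u(s)w(t)u(s')\bigr)\psi(as+bs').
\end{align*}
By the Bruhat decomposition, the block of $\pi(f)$ that maps $\pi_b$ to $\pi_a$ is
\[
\sum_{t\neq0}F_1(a,t)\,\pi(h(t))_{ab}+\sum_{t\neq0}F_2(a,t,b)\,\pi(w(t))_{ab}.
\]
Each matrix $\pi(h(t))$ has $O(q)$ nonzero entries, so the first sums cost $O(q^3)$ in total. There are $O(q)$ pairs $(a,b)$ with $ab=0$, and evaluating the second sums directly for these pairs also costs $O(q^3)$.

Finally, fix $a,b\neq0$. One additive Fourier transform yields the function
\[
F_3(v)=\sum_{t\neq0}F_2(a,t,b)\,\psi(tv),\qquad v\in\bF_q.
\]
By \eqref{e:bessel}, the second sum equals
\[
\pm q^{-1}\sum_{z\in E^1}\chi(z)\,F_3\bigl(\Tr(\bar zx_a\bar x_b)\bigr).
\]
It is therefore obtained for all $\pi$ at once from one Fourier transform on each of the two groups $E^1$. The cost is $O(q\log q)$ for each pair $(a,b)$, which completes the proof.

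\section{Fourier transforms for alternating and classical groups}\label{s:chains}

\subsection{Adapted bases} Let $H\subseteq\Ga$ be finite groups, and fix a Fourier transform of $\bC[H]$. One can choose a Fourier transform of $\bC[\Ga]$ that is {\em adapted} to it. This means that, up to the order of the basis vectors, each $\theta|_H$ is equal to a direct sum $\bigoplus_\tau\tau\otimes1_{m_\tau}$ of the chosen representations of $H$. By Frobenius reciprocity, $m_\tau\leq[\Ga:H]$. If $\sigma\in\Aut(\Ga)$ preserves $H$, then Schur's lemma shows that, up to permutation matrices,
\begin{equation}\label{e:blocks}
W(\sigma,\theta)=\bigoplus_\tau W(\sigma|_H,\tau)\otimes M_\tau,\qquad M_\tau\in\Mat_{m_\tau}(\bC).
\end{equation}

\begin{lem}\label{l:chain}
Let $1=H_0\subset H_1\subset\dots\subset H_k=\Ga$ be a chain of subgroups whose successive indices are at most $b$. Call an element {\em local} if it normalizes all but at most two of the $H_i$. Suppose that each $H_i$ is generated by local elements, and that $\Aut(\Ga)=\Inn(\Ga)\Sigma$, where $\Sigma$ is the stabilizer of the chain. Then $\kappa_0(\Ga)=O(k^2b^5)$.
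\end{lem}

\begin{proof}
Choose successively adapted Fourier transforms $\Phi_j$ of the $\bC[H_j]$. We claim that if $\sigma\in\Aut(H_j)$ preserves all but at most two of $H_0,\dots,H_j$, then every choice of $W(\sigma,\theta)$, for $\theta\in\Phi_j$, costs at most $(j+1)b^3d_\theta$. This is clear for $j=0$. Otherwise let $i<j$ be the largest index with $\sigma(H_i)=H_i$. Then $[H_j:H_i]\leq b^3$. In \eqref{e:blocks}, the matrices $M_\tau$ together cost at most $b^3d_\theta$, and the other factors cost at most $(i+1)b^3d_\theta$ by induction. The claim follows, and with it property (iii).

The claim applies in particular to $\theta(g)$ for a local element $g\in H_j$. Since $H_j/H_{j-1}$ has at most $b$ elements, it has representatives $y$ that are products of fewer than $b$ local elements of $H_j$. Write $f\in\bC[H_j]$ as $\sum_yyf_y$ with $f_y\in\bC[H_{j-1}]$. Once the $\Phi_{j-1}(f_y)$ are known, so are the matrices $\theta(f_y)$, and $\theta(f)=\sum_y\theta(y)\theta(f_y)$ costs a further $O(kb^5d_\theta^2)$. Hence
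\[
L(\Phi_j)/|H_j|\leq L(\Phi_{j-1})/|H_{j-1}|+O(kb^5).
\]
Summing over $j$ gives property (ii).
\end{proof}

\begin{prop}\label{p:degree}
If a nonabelian simple group $S$ embeds in $S_n$, then $\kappa(S)\leq n^{O(1)}$.
\end{prop}

\begin{proof}
We use Lemma \ref{l:cover} and the notation of \S\ref{ss:lie}. Let $S=A_m$ with $8\leq m\leq n$. Take the chain formed by $1$ and the preimages of $A_3\subset A_4\subset\dots\subset A_m$ in $\Ga$. The lifts of the cycles $(j-2,j-1,j)$ are local, and those with $j\leq i$ generate the preimage of $A_i$. The outer automorphism is induced by the transposition $(1,2)$, which preserves the chain. So Lemma \ref{l:chain} applies with $k,b\leq m$.

Now let $S$ be of Lie type. By \cite{LS}, a nontrivial complex representation of $S$ has dimension at least $q^{\delta\ell}$, for an absolute constant $\delta>0$. Thus $q^\ell\leq n^{O(1)}$, and it suffices to show that $\kappa_0(\Ga)\leq q^{O(\ell)}$. For $\ell\leq8$ this follows from the trivial bound $\kappa_0(\Ga)\leq|\Ga|$.

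For $\ell>8$ the type is classical. Shorten the Dynkin diagram repeatedly, keeping its type, by deleting an end node (both end nodes in type $A$), until at most four nodes remain. This gives symmetric sets $J_1\subset\dots\subset J_k$, where $J_k$ is the whole diagram. Put $H_i=\Ga_{J_i}$ and $H_0=1$. By the order formulas, the successive indices are $q^{O(\ell)}$. The elements of $H_1$ normalize every $H_i$. For $j\geq2$, a root subgroup attached to $\pm(J_j\setminus J_{j-1})$ lies in $H_j$ and centralizes $H_{j-2}$, so its elements are local. Diagonal, field and graph automorphisms preserve the chain. Lemma \ref{l:chain} now gives the required bound.
\end{proof}

\subsection{Proof of part (b)} A nonabelian simple section $S$ of $G$ is a section of some composition factor. If that factor is $PSL_2(\bF_q)$, then by Dickson's list of subgroups $S$ is again of this form (recall that $A_5\cong PSL_2(\bF_4)$). Apart from two groups, its universal cover is the corresponding $SL_2$. So $\kappa(S)=O(\log|S|)$ by Proposition \ref{p:sl2} and Lemma \ref{l:cover}.

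Otherwise $S$ is a section of $S_n$. Choose a subgroup $H\subseteq S_n$ of least order that maps onto $S$. The stabilizer of a point moved by $H$ has index at most $n$ in $H$, and by minimality its image in $S$ is a proper subgroup. Hence $S$ embeds in $S_n$, and $\kappa(S)\leq n^{O(1)}$ by Proposition \ref{p:degree}.

Part (b) now follows from Corollary \ref{c:sections}.

\section{Fourier transforms for general finite groups}\label{s:general}

\subsection{} Fix a real number $\eta>\omega$. In this section implied constants may depend on $\eta$. Multiplying a variable square matrix of size $s$ by a fixed one costs $O(s^\eta)$. Consequently, applying a fixed matrix of size $s$ to $t$ vectors costs
\begin{equation}\label{e:mm}
O\bigl(\lceil t/s\rceil s^\eta\bigr)=O\bigl((1+s/t)\cdot st\cdot s^{\eta-2}\bigr).
\end{equation}

\begin{thm}[Umans \cite{umans}]\label{t:umans}
For every finite group $H$ we have $L(H)=O(|H|^{\eta/2})$.
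\end{thm}

A change of bases in the irreducible representations costs $O(\sum_\tau d_\tau^\eta)=O(|H|^{\eta/2})$, so this bound holds for every Fourier transform of $H$. It also holds for their inverses, by the Fourier inversion formula and the fact that the transpose of a matrix $M$ of size $n$ costs $O(L(M)+n)$ (see \cite{BC}).

\begin{prop}\label{p:double}
Let $H\subseteq\Ga$ be a subgroup of index $b$ with $r$ double cosets, and suppose that the conjugacy class of $H$ is stable under $\Aut(\Ga)$. Then
\[
\kappa_0(\Ga)=O\bigl(r\cdot\max(|H|^{1/2},b)^{\eta-2}\bigr).
\]
\end{prop}

\subsection{Proof of Proposition \ref{p:double}} Fix a Fourier transform for each subgroup of $H$, and let $\Phi$ be a Fourier transform of $\bC[\Ga]$ adapted to that of $H$. Let $\Sigma$ be the stabilizer of $H$ in $\Aut(\Ga)$, so that $\Aut(\Ga)=\Inn(\Ga)\Sigma$. Each tensor factor in \eqref{e:blocks} has size at most $\max(|H|^{1/2},b)$, and also at most $d_\theta$. So property (iii) follows from \eqref{e:mm}. It remains to bound $L(\Phi)$.

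\medbreak

For subgroups $K,K'\subseteq H$, call a $(K,K')$-bimodule {\em standard} if it is a direct sum of bimodules $V_\rho\otimes V_\tau^*$ with their matrix coordinates, where $\rho$ and $\tau$ are among the chosen irreducible representations of $K$ and $K'$. We first construct an isomorphism from $\bC[\Ga]$ to a standard $(H,H)$-bimodule, one double coset at a time.

Fix $g\in\Ga$, and put $K=H\cap gHg^{-1}$ and $e=[H:K]$. Then
\[
\bC[HgH]=\bC[H]\otimes_{\bC[K]}\bC[gH].
\]
A Fourier transform of $H$, followed by a change of bases on the left, takes $\bC[gH]$ to a standard $(K,H)$-bimodule at cost $O(|H|^{\eta/2})$. Write this bimodule as $\bigoplus_\rho V_\rho\otimes R_\rho$, where $R_\rho$ is a direct sum of right modules $V_\tau^*$. Since $\bC[gH]$ is free of rank $e$ over $\bC[K]$, we have $\dim R_\rho=ed_\rho$. Using this map once for each coset in $H/K$, we compute an isomorphism
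\begin{equation}\label{e:half}
\bC[HgH]\longrightarrow\bigoplus_\rho\bigl(\Ind_K^HV_\rho\bigr)\otimes R_\rho.
\end{equation}

Next consider the $(H,K)$-bimodule $\bigoplus_\rho(\Ind_K^HV_\rho)\otimes V_\rho^*$. It is taken to $\bC[H]$ by $e$ inverse Fourier transforms of $K$, and from there to a standard bimodule by a Fourier transform of $H$ and a change of bases on the right. The total cost is $O(|H|^{\eta/2})$. By Schur's lemma the composite has the form $\bigoplus_\rho I_\rho\otimes1$, where $I_\rho$ is an $H$-isomorphism from $\Ind_K^HV_\rho$ to a direct sum of chosen representations. Thus one use of the composite applies $I_\rho$ to $d_\rho$ arbitrary vectors, for all $\rho$ simultaneously. With $e$ uses we apply $\bigoplus_\rho I_\rho\otimes1_{R_\rho}$ to the right side of \eqref{e:half}, which makes it standard.

The numbers $e$ for the various double cosets add up to $b$. We have therefore computed, at cost $O(b|H|^{\eta/2})=O(|\Ga|\,|H|^{(\eta-2)/2})$, a bimodule isomorphism
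\begin{equation}\label{e:standard}
\bC[\Ga]\longrightarrow\bigoplus_{\tau',\tau}V_{\tau'}\otimes\bC^{m(\tau',\tau)}\otimes V_\tau^*.
\end{equation}
Here $m(\tau',\tau)$ is the multiplicity of $\tau'$ in $(\Ind_H^\Ga\tau)|_H$.

\medbreak

Since $\Phi$ is adapted, it is, up to the order of coordinates, another isomorphism onto the same standard bimodule. By Schur's lemma it is obtained from \eqref{e:standard} by applying, for each pair $(\tau',\tau)$, a fixed matrix of size $m=m(\tau',\tau)$ to $t=d_{\tau'}d_\tau$ vectors. We have $md_{\tau'}\leq bd_\tau$, and by symmetry $md_\tau\leq bd_{\tau'}$, so $m\leq b$. Mackey's formula gives $m\leq rt$. Finally, the products $mt$ add up to $|\Ga|$. By \eqref{e:mm}, this last stage costs $O(r\,|\Ga|\,b^{\eta-2})$, and the proposition is proved.

\subsection{Choice of a parabolic subgroup} We return to the notation of \S\ref{ss:lie}.

\begin{lem}\label{l:parabolic}
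Every irreducible root system has a symmetric set $J$ of simple roots such that
\[
\frac17\leq\frac{\nu-\nu_J}{2\nu+\ell}\leq\frac37.
\]
\end{lem}

\begin{proof}
If $h$ is the Coxeter number, then $\nu/(2\nu+\ell)=h/(2h+2)$. For $h\leq6$ we take $J=\varnothing$. For $h>6$ this ratio lies between $3/7$ and $1/2$, so it suffices to find $J$ with $1/7\leq\nu_J/\nu\leq2/3$.

For $F_4$, $E_6$, $E_7$, $E_8$ we take the subdiagrams $B_2$, $D_4$, $E_6$, $E_6$. The ratios are $4/24$, $12/36$, $36/63$, $36/120$.

The remaining types are $A_\ell$ with $\ell\geq6$, $B_\ell$ and $C_\ell$ with $\ell\geq4$, and $D_\ell$ with $\ell\geq5$. Shorten the diagram as in the proof of Proposition \ref{p:degree}, and stop as soon as $\nu_J/\nu\leq2/3$. Each step taken retains more than a third of the positive roots, so at the end $\nu_J/\nu>2/9>1/7$.
\end{proof}

\subsection{Proof of part (c)} Let $S$ be a simple group of Lie type, and apply Proposition \ref{p:double} to $H=P_J\subseteq\Ga$, with $J$ as in Lemma \ref{l:parabolic}. The number of double cosets is at most the order of the Weyl group, which is $2^{O(\ell\log2\ell)}$. Since $\ell^2=O(\log|S|)$, this number, the order of $Z$, and all factors $2^{O(\ell)}$ are $|S|^{o(1)}$ as $|S|\to\infty$. By the lemma, both $[\Ga:H]$ and $|H|^{1/2}$ are at most $|S|^{3/7+o(1)}$. Lemma \ref{l:cover} now gives
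\[
\kappa(S)\leq|S|^{\frac37(\eta-2)+o(1)}.
\]
For alternating groups, Proposition \ref{p:degree} gives the stronger bound $\kappa(S)\leq|S|^{o(1)}$.

Given $\varepsilon>0$, take $\eta=\omega+\varepsilon$. Then every nonabelian simple section $S$ of a finite group $G$ satisfies
\[
\kappa(S)=O_\varepsilon\bigl(|G|^{\frac37(\omega-2)+\varepsilon/2}\bigr).
\]
Corollary \ref{c:sections} yields part (c) and completes the proof of the theorem.

\begin{thebibliography}{99}

\bibitem{baum} U.~Baum, {\em Existence and efficient construction of fast Fourier transforms on supersolvable groups}, Comput. Complexity {\bf 1} (1991), 235--256.

\bibitem{BC} U.~Baum and M.~Clausen, {\em Some lower and upper complexity bounds for generalized Fourier transforms and their inverses}, SIAM J. Comput. {\bf 20} (1991), 451--459.

\bibitem{BCT} U.~Baum, M.~Clausen and B.~Tietz, {\em Improved upper complexity bounds for the discrete Fourier transform}, Appl. Algebra Engrg. Comm. Comput. {\bf 2} (1991), 35--43.

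\bibitem{beth} T.~Beth, {\em On the computational complexity of the general discrete Fourier transform}, Theoret. Comput. Sci. {\bf 51} (1987), 331--339.

\bibitem{boyarchenko} M.~Boyarchenko, {\em Base change maps for unipotent algebra groups}, arXiv preprint, January 2006.

\bibitem{bump} D.~Bump, {\em Automorphic Forms and Representations}, Cambridge University Press, 1997.

\bibitem{clausen} M.~Clausen, {\em Fast generalized Fourier transforms}, Theoret. Comput. Sci. {\bf 67} (1989), 55--63.

\bibitem{CB} M.~Clausen and U.~Baum, {\em Fast Fourier Transforms}, BI-Wissenschaftsverlag, 1993.

\bibitem{clifford} A.~H.~Clifford, {\em Representations induced in an invariant subgroup}, Ann. of Math. {\bf 38} (1937), 533--550.

\bibitem{GLS} D.~Gorenstein, R.~Lyons and R.~Solomon, {\em The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{HU} C.~C.-Y.~Hsu and C.~Umans, {\em A fast generalized DFT for finite groups of Lie type}, Proc. 29th ACM--SIAM Symposium on Discrete Algorithms, 2018.

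\bibitem{LR} J.~D.~Lafferty and D.~Rockmore, {\em Fast Fourier analysis for $SL_2$ over a finite field and related numerical experiments}, Experiment. Math. {\bf 1} (1992), 115--139.

\bibitem{LS} V.~Landazuri and G.~M.~Seitz, {\em On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra {\bf 32} (1974), 418--443.

\bibitem{mackey} G.~W.~Mackey, {\em Unitary representations of group extensions. I}, Acta Math. {\bf 99} (1958), 265--311.

\bibitem{MRsurvey} D.~K.~Maslen and D.~N.~Rockmore, {\em Generalized FFTs: a survey of some recent results}, in: Groups and Computation II, DIMACS Series {\bf 28}, Amer. Math. Soc., 1997.

\bibitem{MR} D.~K.~Maslen and D.~N.~Rockmore, {\em Separation of variables and the computation of Fourier transforms on finite groups, I}, J. Amer. Math. Soc. {\bf 10} (1997), 169--214.

\bibitem{rockmore} D.~Rockmore, {\em Fast Fourier analysis for abelian group extensions}, Adv. in Appl. Math. {\bf 11} (1990), 164--204.

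\bibitem{umans} C.~Umans, {\em Fast generalized DFTs for all finite groups}, Proc. 60th IEEE Symposium on Foundations of Computer Science, 2019.

\bibitem{weil} A.~Weil, {\em Sur certains groupes d'op\'erateurs unitaires}, Acta Math. {\bf 111} (1964), 143--211.

\end{thebibliography}

\end{document}
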